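# Edge universality for every polynomial in independent Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anderson proved that the norm of a noncommutative polynomial in independent Wigner matrices with finite fourth moments converges to its free limit, and suggested that edge universality should also hold. We determine the fluctuations on the scale $N^{-2/3}$ for every polynomial with matrix coefficients, under fourth moments and with no regularity assumption on the edge. The limit is always a maximum of finitely many independent Tracy–Widom variables with nonnegative scale factors. The factors are positive exactly when an explicit integral of the limiting spectral measure converges. Under an irreducibility condition the limit is a single Tracy–Widom law.

## 1. Introduction

For $\alpha=1,\dots,d$ let $X_\alpha=N^{-1/2}(x^\alpha_{ij})_{i,j\le N}$ be Hermitian. The variables $x^\alpha_{ij}$, $i\le j$, are independent and centered, have finite fourth moments, and have laws depending only on $\alpha$ and on whether $i=j$. Also $\mathbb E|x_{12}^\alpha|^2=1$, and the real and imaginary parts of $x^\alpha_{12}$ are independent. These are the hypotheses of Anderson [A]. We add one convention: if $x^\alpha_{12}$ is purely imaginary, then $X_\alpha$ has zero diagonal.

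Let $s=(s_1,\dots,s_d)$ be free standard semicircular variables with trace $\tau$. For self-adjoint $P\in M_n(\mathbb C\langle x_1,\dots,x_d\rangle)$, let $\mu_P$ be the spectral measure of $P(s)$ for $\operatorname{tr}\otimes\tau$, of total mass $n$. Put $\lambda_+=\max\operatorname{spec}P(s)$, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $P(X)$.

The Airy$_\beta$ point process is normalized to have density $\sim\sqrt{|x|}/\pi$ at $-\infty$. Its largest point is $\mathrm{TW}_\beta$.

**Theorem 1.1.** *Let $P$ be any self-adjoint matrix polynomial. There are independent Airy processes $\mathcal A_1,\dots,\mathcal A_r$ with indices $\beta_j\in\{1,2,4\}$, and finitely many constants $c_{jl}\ge0$, such that for every $k$*
$$\big(N^{2/3}(\lambda_i-\lambda_+)\big)_{i\le k}\ \Longrightarrow\ \text{the $k$ largest points of the multiset }\bigcup_{j,l}c_{jl}\mathcal A_j .$$
*These data depend only on $P$ and the numbers $\mathbb E(x^\alpha_{12})^2$. Moreover:*

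* *(Soft edge.) If $\int(\lambda_+-x)^{-1}d\mu_P<\infty$, then all $c_{jl}>0$, and $\mu_P[\lambda_+-x,\lambda_+]\sim\frac2{3\pi}\sum_{j,l}(x/c_{jl})^{3/2}$ as $x\downarrow0$.*
* *(Hard edge.) Otherwise some $c_{jl}=0$, which contributes infinitely many points at $0$.*

**Corollary 1.2.** *For every matrix polynomial $P$, self-adjoint or not, there are constants $c_j\ge0$ and independent Tracy–Widom variables such that*
$$N^{2/3}\big(\|P(X)\|-\|P(s)\|\big)\Longrightarrow\max_{j\le r}c_j\,\mathrm{TW}_{\beta_j}.$$
*If $P\neq0$ is homogeneous of positive degree, all $c_j>0$.*

**Corollary 1.3.** *Let $P$ be a nonconstant self-adjoint scalar polynomial such that $\lambda_+-P$ is not a product of two nonconstant polynomials. Then the edge is soft and $N^{2/3}(\lambda_1-\lambda_+)\Rightarrow c\,\mathrm{TW}_\beta$ with $c>0$.*

*If every $x_{12}^\alpha$ has nondegenerate real and imaginary parts, then $\beta=2$. If the matrices and the coefficients of $P$ are real, then $\beta=1$. In these two cases the limit in Theorem 1.1 is a single process $c\mathcal A$.*

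The hypothesis of Corollary 1.3 holds whenever the top-degree part of $P$ does not factor. Examples are $x_1x_2+x_2x_1$ and $x_1^k+x_2^k$, with arbitrary lower-order terms.

The general form of the limit is needed. For $P=x^2$ it is a maximum of two variables, and for $P=x^3-3x$ it is $\max(9\,\mathrm{TW}_\beta,0)$. For $P=-x^2$ it is $0$. We do not study the finer scales present at hard edges.

### Previous work and method

Norm convergence is due to Haagerup–Thorbjørnsen [HT] for GUE matrices and to Anderson [A] under fourth moments. For general Gaussian polynomials, upper bounds on $\|P(X)\|-\|P(s)\|$ of order $N^{-1/2+o(1)}$ are known [P, CGH]. Fronk, Krüger and Nemish [FKN] obtained the rate $N^{-2/3+o(1)}$ for quadratic polynomials, assuming all moments and without a limit law.

Tracy–Widom limits were known for special models. These include a single Wigner matrix under the optimal tail condition [LY] and small polynomial perturbations of one GUE matrix [FG]. The general question is raised in [A] and appears among the open problems in van Handel's survey [vH].

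In the bulk, Erdős, Krüger and Nemish [EKN] proved local laws under stability hypotheses. Guionnet, Huang and Wang [GHW] recently proved bulk universality for noncomposite polynomials at all but finitely many energies. As they do, we identify the limit through the Bourgade–Huang characterization by loop equations [BH].

The edge is one prescribed energy and cannot be discarded as exceptional. The Dyson equation can be unbounded or highly degenerate there. Our main new ingredients handle this:

1. A decomposition of an arbitrary edge into irreducible linear pencils, each with a square-root edge, and an isotropic remainder (§2).
2. A description of the null vectors of these pencils in all representations of the Cuntz–Toeplitz algebra. It turns norm convergence into control of edge eigenvectors (§3).
3. A proof that the remainder only changes scale factors or adds points at $0$ (§6).

### Conventions and quoted results

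"W.h.p." means with probability tending to one. "W.o.p." means with probability at least $1-N^{-p}$ for every $p$ and large $N$. Inner products are linear on the right.

Split each $X_\alpha$ into its real and imaginary parts, rescale, and treat these as separate variables. This does not change $\mu_P$, and now
$$X_\alpha^{\mathsf T}=\epsilon_\alpha X_\alpha,\qquad\epsilon_\alpha=\pm1 .$$
Truncate the entries of $X_\alpha$ at a level tending to $0$ slowly, then recenter and rescale. This changes the matrices by $o_{\mathbb P}(1/N)$ in norm. So we also assume $|X^\alpha_{ij}|\le\delta_N\to0$.

Call a rational matrix expression *regular* if all its inverses exist at $s$.

**(S)** [A] *If $a$ is a regular self-adjoint expression and $\varepsilon>0$, then w.h.p. $a(X)$ is defined and its spectrum lies within $\varepsilon$ of $\operatorname{spec}a(s)$.*

Anderson proves this for polynomials. The extension follows by approximating each inverse by a polynomial and using a Neumann series.

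**(BH)** [BH, Theorem 1.12, reflected] *Let $\beta>0$ be rational. Let $\mathfrak s_N(w)=b_N+\sum_a(y_a-w)^{-1}$, with $b_N$ real and $\{y_a\}$ a finite random real configuration, and suppose $\mathfrak s_N(w)$ has all moments. Suppose that for every $p\ge1$, locally uniformly in nonreal $w_1,\dots,w_p$,*
$$\mathbb E\Big[\big(\mathfrak s_N^2+(\tfrac2\beta-1)\mathfrak s_N'+w_1\big)\prod_{k=2}^p\mathfrak s_N(w_k)+\frac2\beta\sum_{k=2}^p\partial_{w_k}\frac{\mathfrak s_N(w_1)-\mathfrak s_N(w_k)}{w_1-w_k}\prod_{l\ne1,k}\mathfrak s_N(w_l)\Big]\to0,\tag{1}$$
*where omitted arguments are $w_1$. Then $\{-y_a\}$ converges in law, for the vague topology, to Airy$_\beta$.*

## 2. Linear pencils at an edge

A *pencil* is $L=A_0+\sum_\alpha A_\alpha x_\alpha$ with constant matrix coefficients. Realize $s_\alpha=\ell_\alpha+\ell_\alpha^*$ on full Fock space, where $\ell_\alpha^*\ell_{\alpha'}=\delta_{\alpha\alpha'}$. For self-adjoint $L$ of size $m$ put
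$$S(g)=\sum_{\alpha\ge1} A_\alpha gA_\alpha,\qquad D(g,Z)=1+(Z-A_0+S(g))g .$$
For a matrix $Z$ with $\operatorname{Im}Z>0$, the matrix $M(Z)=\tau((L(s)-Z)^{-1})$, with $\tau$ applied entrywise, is the unique solution of $D(M,Z)=0$ with $\operatorname{Im}M>0$ [HRS].

Write $n_-$ for the number of negative eigenvalues. At $s$ it denotes $\operatorname{tr}\otimes\tau$ of the negative spectral projection. It is monotone and invariant under congruence.

We say $L$ has a *left gap* if $\operatorname{spec}L(s)$ misses some interval $(-c,0)$. Equivalently, $n_-(L(s)+\delta)=n_-(L(s))$ for small $\delta>0$, so this property is invariant under congruence. If also $0\in\operatorname{spec}L(s)$, then $L$ has an *edge*.

For a tuple $T=(T_\alpha)$ of square matrices put
$$L_T=1+\sum T_\alpha^2-\sum T_\alpha x_\alpha,\qquad\mathcal T(g)=\sum T_\alpha gT_\alpha^* .$$
Call $T$ *stable* if $\mathcal T^k(1)\to0$. To a solution of $D(M,0)=0$ we attach $T_\alpha=-MA_\alpha$. Then $ML=L_T$. Since $M$ is invertible, iteration gives
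$$V_0=MM^*+\mathcal T(V_0)\text{ for some }V_0\ge0\quad\Longrightarrow\quad T\text{ is stable}.\tag{2}$$

**Lemma 2.1.** *(a) If $T$ is stable, $L_T(s)$ is invertible.*

*(b) If $L$ is self-adjoint and $L(s)$ is invertible, then the tuple attached to $M(0)$ is stable, and w.h.p. $n_-(L(X))=Nn_-(L(s))$.*

*Proof.* (a) We use a Fock space factorization in the spirit of Lehner [L]:
$$L_T(s)=\Big(1-\sum T_\alpha\otimes\ell_\alpha^*\Big)\Big(1-\sum T_\alpha\otimes\ell_\alpha\Big).$$
The $k$th power of either sum has norm at most $(\sum_{|w|=k}\|T_w\|^2)^{1/2}$, which tends to $0$.

(b) Here $M=M(0)$ is Hermitian, and $V_0=M'(0)$ satisfies (2). The pencils
$$M^{-1}L_{tT}=M^{-1}+t^2S(M)+t\sum A_\alpha x_\alpha,\qquad0\le t\le1,$$
are self-adjoint and invertible at $s$. By (S) and compactness, w.h.p. they are all invertible at $X$. They join $L$ to the constant $M^{-1}$. ∎

For a pencil $Q$ and a subspace $V$, let $QV$ be the sum of the images of $V$ under all coefficients of $Q$, including the constant one. Put $\operatorname{def}V=\dim V-\dim QV$. A square pencil is *full* if all defects are $\le0$. It is *irreducible* if moreover all proper nonzero subspaces have negative defect. In suitable orthonormal bases, a full pencil is block triangular with irreducible diagonal blocks.

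The next lemma is related to Kargin's result for homogeneous pencils [K].

**Lemma 2.2.** *Let $Q$ be irreducible, and let $M(z)$ belong to $L=\begin{pmatrix}0&Q\\Q^*&0\end{pmatrix}$. Then $M(i\eta)$ is bounded for $0<\eta\le1$. In particular $Q(s)$ and $Q(s)^*$ are injective. If $Q(s)$ is not invertible, then for some $c,\nu>0$,*
$$\psi(\eta):=\int\frac{d\mu_L(x)}{x^2+\eta^2}\sim c\eta^{-\nu}\qquad(\eta\downarrow0).$$

*Proof.* Let $Q$ have size $m$ and coefficients $Q_0,\dots,Q_d$. We first show:

(∗) *If $a,b>0$ and all $aQ_\alpha b$ are bounded, then $\det a\det b\le C$. If also $\det a\det b\ge c$, then $\|a\|\|b\|\le C$.*

By irreducibility and compactness, any two nonzero subspaces with dimensions summing to at least $m$ contain unit vectors $v',v$ with $\max_\alpha|\langle v',Q_\alpha v\rangle|\ge c$. Apply this to the top eigenspaces of $a$ and $b$. Their decreasingly ordered eigenvalues satisfy $a_jb_k\le C$ whenever $j+k\ge m$. Multiplying over $j+k=m+1$ gives the first claim. Multiplying over $j+k=m$ gives $\det a\det b\le Ca_mb_m$. Since $a_1b_1=(a_1b_m)(a_mb_1)/(a_mb_m)$, the second follows.

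Now put $M=M(i\eta)$ and $V=\operatorname{Im}M$. The matrix $V$ is block diagonal, with two blocks of equal trace, and $V=M(\eta+S(V))M^*$. Put
$$a=(\eta+S(V))^{-1/2}=a'\oplus a'',\qquad b=V^{1/2}=b'\oplus b''.$$
Then $M=bua$ with $u$ unitary. The matrices $\hat T_\alpha=b^{-1}MA_\alpha b=uaA_\alpha b$ satisfy
$$\sum\hat T_\alpha\hat T_\alpha^*\le1,\qquad ua(A_0-i\eta)b=1+\sum\hat T_\alpha^2 .$$
So $a'Q_\alpha b''$ and $a''Q_\alpha^*b'$ are bounded for all $\alpha\ge0$. Also $\operatorname{tr}MS(M)=\sum\operatorname{tr}\hat T_\alpha^2$ is bounded.

Differentiating the Dyson equation gives
$$\frac d{d\eta}\Big(\log|\det M|-\tfrac12\operatorname{Re}\operatorname{tr}MS(M)\Big)=-\operatorname{tr}V\le0 .$$
Hence $\det a\det b=|\det M|\ge c$. By (∗), both $\det a'\det b''$ and $\det a''\det b'$ are bounded above, and therefore also below. So $\|a'\|\|b''\|$ and $\|a''\|\|b'\|$ are bounded. As $\|b'\|\asymp\|b''\|$, the matrix $M$ is bounded. In particular $\mu_L$ has no atom at $0$.

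Suppose $\psi=\operatorname{tr}V/\eta$ stays bounded. A subsequential limit of $(M,V/\eta)$ then satisfies (2), so $L(s)$ is invertible. Otherwise $\psi\to\infty$. By the uniqueness of $M$ and the Tarski–Seidenberg theorem, $\psi$ is semialgebraic, so it is asymptotic to a power. ∎

Call a self-adjoint irreducible pencil with an edge *critical*. The quantity $\sigma$ below is familiar from [AEK], where a flatness hypothesis is imposed.

**Proposition 2.3.** *Let $L$ be critical.*

*(a) $\int|x|^{-1}d\mu_L<\infty$, and $M=\tau(L(s)^{-1})$ is an isolated Hermitian zero of $D(\cdot,0)$.*

*(b) The $T_\alpha$ have no nontrivial common invariant subspace. The fixed points of $\mathcal T$ are the multiples of a matrix $B>0$ with $\operatorname{tr}B=1$. Moreover $\sigma:=\operatorname{tr}[(M^{-1}B)^3]>0$.*

*(c) Near $(g,z)=(M,0)$,*
$$z+\chi(t)^2=\operatorname{tr}\big(\mathsf K(g,z)D(g,z)\big),\qquad t=\operatorname{tr}(g-M).\tag{3}$$
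*Here $\mathsf K$ and $\chi$ are analytic, $\mathsf K(M,0)=M^{-1}B$, and $\chi(t)=\sqrt\sigma\,t+O(t^2)$ is real for real $t$.*

*(d) $M(z)\to M$ as $z\to0$, and $\mu_L[0,x]\sim\frac2{3\pi}\sigma^{-1/2}x^{3/2}$.*

*Proof.* Lemma 2.2 with $Q=L$ shows that $\int(x-i\eta)^{-1}d\mu_L$ is bounded. With the left gap, this gives $\int|x|^{-1}d\mu_L<\infty$. Thus $M(z)\to M$ as $z\uparrow0$, and $D(M,0)=0$.

A subspace $V$ invariant under all $T_\alpha$ satisfies $LV\subset M^{-1}V$, so it is trivial. By Lemma 2.1(b) and continuity, $\mathcal T$ has spectral radius at most $1$. If $1-\mathcal T$ were invertible, the implicit function theorem would continue $M(z)$ analytically across $0$, contradicting $0\in\operatorname{supp}\mu_L$. So $1$ is an eigenvalue. The Perron–Frobenius theorem for irreducible positive maps [EH] says that it is simple and has a positive definite eigenvector $B$. Note that $S(B)=M^{-1}BM^{-1}$.

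At $(M,0)$ we have $\dot D=\dot zM-M^{-1}\dot g+S(\dot g)M$, and so $\operatorname{tr}(M^{-1}B\dot D)=\dot z$. Hence $\dot D=0$ forces $\dot z=0$ and $\dot g\in\mathbb CB$. It follows that $(D,t)$ are local analytic coordinates. The solutions of $D=0$ form a curve $(M_t,\phi(t))$, Hermitian for real $t$, with $M_t=M+tB+O(t^2)$. In these coordinates
$$z=\phi(t)+\operatorname{tr}(\mathsf KD)$$
with $\mathsf K$ as stated. Expand $\phi(t)1=A_0-M_t^{-1}-S(M_t)$ and take the trace against $B$. This gives $\phi(t)=-\sigma t^2+O(t^3)$.

For small $z<0$, the point $(M(z),z)$ lies on the curve with $t<0$. So $\phi(t)\sim-c(-t)^k$ for some $c>0$ and $k\ge2$. If $k\ge3$, the equation $\phi(t)=i\eta$ has two small solutions with arguments near $\pi-\frac\pi{2k}$ and $\pi-\frac{5\pi}{2k}$. Both have $\operatorname{Im}M_t>0$, contradicting uniqueness.

Thus $k=2$, $\sigma>0$, and $\phi=-\chi^2$. This also shows that $M$ is isolated. By analytic continuation $M(z)=M_t$ with $\chi(t)=-\sqrt{-z}$, which gives (d). ∎

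The congruence $L\mapsto a^*La$ sends $M$ to $a^{-1}M(a^*)^{-1}$ and $T_\alpha$ to $a^{-1}T_\alpha a$. Taking for $a$ a multiple of $B^{1/2}$, we can arrange $B=1/m$ and $\sigma=1$. We then call $L$ *normalized*. In that case
$$\sum T_\alpha T_\alpha^*=1,\qquad\sum T_\alpha^*M^{-2}T_\alpha=S(1)=M^{-2},\qquad\operatorname{tr}M^{-3}=m^3.\tag{4}$$
A *split pencil* is a direct sum
$$H=\bigoplus_j(L_j\otimes1_{k_j})\oplus H_0,$$
where the $L_j$ are normalized and pairwise unitarily inequivalent, and $H_0$ is self-adjoint with $H_0(s)$ invertible.

**Proposition 2.4 (normal form).** *Let $L$ be self-adjoint with a left gap. There are an orthogonal decomposition $\mathbb C^m=U\oplus Y\oplus W$, an invertible map $\iota$ onto $Y$, a split pencil $H$, and pencils $Q,R,R'$ such that the quadratic form of $L$ at $(v,\iota y,v')$ is*
$$\langle y,Hy\rangle+2\operatorname{Re}\langle v',Qv+Ry\rangle+\langle v',R'v'\rangle .\tag{5}$$
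*Either $Q$ is square and full, or $\dim U>\dim W$. The operator $Q(s)$ has dense range, and $n_-(L(s))=\dim W+n_-(H(s))$.*

*Proof.* Defect is supermodular:
$$\operatorname{def}(V+V')+\operatorname{def}(V\cap V')\ge\operatorname{def}V+\operatorname{def}V' .$$
Put $V^\circ=(LV)^\perp$. Since $LV^\circ\subset V^\perp$, we have $\operatorname{def}V^\circ\ge\operatorname{def}V$. So if $V$ has maximal defect, then so does $V\cap V^\circ$. This subspace is *isotropic*, meaning orthogonal to its image under $L$.

Among isotropic subspaces of maximal defect choose $U$ of largest dimension. Put $W=LU$ and $Y=(U\oplus W)^\perp$. This gives (5), with $\iota=1$ and the compression $L_Y$ in place of $H$.

The pencil $L_Y$ has no nonzero isotropic subspace of defect $\ge0$, since one could be added to $U$. So $L_Y$ is full, and each $V$ of defect $0$ for $L_Y$ satisfies $Y=V\oplus V^\circ$. Take $V$ minimal nonzero and iterate on $V^\circ$. This shows that $L_Y$ is congruent to a direct sum of irreducible self-adjoint pencils.

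Append to $Q$ a further $\operatorname{def}U$ rows whose entries are new variables. The result is square and full. By triangular form and Lemma 2.2, it has dense range at semicircular variables. Hence so does $Q(s)$. (This is also a case of [MSY].)

Let $\Pi_Y$ be the projection onto $Y$. We claim that for $\delta\ge0$,
$$n_-(L(s)+\delta\Pi_Y)=\dim W+n_-(L_Y(s)+\delta).$$
Restriction to $U\oplus Y$ gives "$\le$". For "$\ge$", take $v'$ in the spectral subspace $\{QQ^*\ge\varepsilon\}$, take $y$ in $\{L_Y+\delta\le-\varepsilon\}$, and put $v=-KQ^*v'$. For large $K$ the form is negative definite on these vectors. Now let $\varepsilon\to0$.

The left side is constant for small $\delta\geq 0$, so $L_Y$ has a left gap. Each irreducible summand is therefore invertible at $s$ or critical. Normalize the critical summands and identify equivalent ones. ∎

## 3. Null vectors

A *representation* means a unital $*$-representation of the Cuntz–Toeplitz algebra $C^*(\ell_1,\dots,\ell_d)$ on a Hilbert space $\mathcal H$. A *null vector* of $L$ is $\xi\in\mathbb C^m\otimes\mathcal H$ with $L(s)\xi=0$. By the GNS construction, a pencil with an edge has a nonzero null vector in some representation.

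The next lemma shows that null vectors are finitely correlated. Its Schur lemma argument is standard for finitely correlated states; see [FNW].

**Lemma 3.1.** *Let $\xi,\xi'$ be null vectors of normalized pencils $L,L'$ in one representation. Then $\xi=\sum_\alpha(T_\alpha\otimes\ell_\alpha)\xi$, so $\ell_\alpha^*\xi=T_\alpha\xi$. The matrix $\Gamma_{ab}=\langle\xi'_b,\xi_a\rangle$ equals $m^{-1}\langle\xi',\xi\rangle1$ if $L=L'$. It vanishes if $L,L'$ are unitarily inequivalent.*

*Proof.* Put $V=\sum T_\alpha\otimes\ell_\alpha$. By (4), $\tilde V=M^{-1}VM$ is an isometry. Also
$$L(s)=M^{-1}(1-\tilde V^*)(1-V).$$
So $y=(1-V)\xi$ is fixed by $\tilde V^*$, and hence by $\tilde V$. Thus $My$ is fixed by $V$. Its Gram matrix is then fixed by $\mathcal T$, so it equals $c1$ for some $c\ge0$. But
$$c\operatorname{tr}M^{-3}=\langle y,M^{-1}y\rangle=\langle y,(1-\tilde V)M^{-1}\xi\rangle=0 .$$
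Therefore $y=0$.

It follows that $\Gamma=\sum T_\alpha\Gamma T_\alpha'^*$, which settles the case $L=L'$. In general put $\Delta_\alpha=T_\alpha^*\Gamma-\Gamma T_\alpha'^*$. Then
$$\sum\Delta_\alpha^*\Delta_\alpha=\mathcal T'(\Gamma^*\Gamma)-\Gamma^*\Gamma .$$
By (4), the trace of the right side against $M'^{-2}$ vanishes. So all $\Delta_\alpha=0$, and $\Gamma^*\Gamma$ is scalar.

If $\Gamma\ne0$, irreducibility makes it a multiple of a unitary. After conjugating $L'$ we may assume $T'=T$. Then $M^{-1}T_\alpha M=T_\alpha^*=M'^{-1}T_\alpha M'$, so $M'M^{-1}$ is a real scalar. By (4) it equals $1$, and $L'=L$. ∎

**Proposition 3.2.** *Let $H$ be split and let $a$ be a regular self-adjoint expression of the same size. There are Hermitian $k_j\times k_j$ matrices $\omega_j(a)$ such that $\omega(a)=\bigoplus_j(1\otimes\omega_j(a))\oplus0$ satisfies*
$$\langle\xi,a(s)\xi\rangle=\langle\xi,\omega(a)\xi\rangle$$
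*for all null vectors of $H$. For every $\varepsilon>0$ there is $K$ such that, at $s$ and w.h.p. at $X$,*
$$\pm(a-\omega(a))\le\varepsilon+KH^2.\tag{6}$$

*Proof.* Polynomials in $s$ are combinations of operators $\ell_u\ell_w^*$, where $u,w$ are words. By Lemma 3.1, $\langle\xi'_b,\ell_u\ell_w^*\xi_a\rangle$ is a fixed linear function of $\Gamma$. This proves the first assertion for polynomials. It extends by norm continuity.

Suppose (6) fails at $s$, with one fixed sign, for all $K$. Then there are states $\varphi_K$ with $\pm\varphi_K(a-\omega(a))>\varepsilon+K\varphi_K(H^2)$. The GNS vector of a weak limit point is a null vector that violates the first assertion. The statement at $X$ follows from (S). ∎

The next lemma is needed only at hard edges. It turns a Hilbert space solution into an exact algebraic identity. Compare the rationality criterion in [Mi].

**Lemma 3.3.** *Let $\xi$ be a unit null vector of a normalized pencil $L$, and suppose its components generate the representation. Let $Q,R$ be rectangular pencils. Suppose $Q(s)v+R(s)\xi=0$ is solvable, and let $v$ be the solution of least norm. Then there are a regular expression $\mathsf r$ and a constant matrix $\mathsf c$ with*
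$$v=\mathsf r(s)\xi,\qquad Q\mathsf r+R=\mathsf cL.$$
*The second identity holds at every tuple where $\mathsf r$ is defined.*

*Proof.* Let $\mathcal K_0$ be the span of the components of $\xi$. It is invariant under the $\ell_\alpha^*$ and contained in $\mathcal K_1=\sum_\alpha\ell_\alpha\mathcal K_0$. With $\mathcal W=\mathcal K_1\ominus\mathcal K_0$ we get
$$\mathcal H=\mathcal K_0\oplus\bigoplus_w\ell_w\mathcal W,\qquad\sum\ell_\alpha\ell_\alpha^*=1 .$$
Write $v=v_0+\sum_w\ell_wv(w)$ accordingly.

Let $\mathcal E$ be the space of square-summable functions $f$ on words, with values in the same finite-dimensional space as $v(\cdot)$, such that for all $\alpha$ and all words $u$,
$$Q_0f(\alpha u)+Q_\alpha f(u)+\sum_{\alpha'}Q_{\alpha'}f(\alpha'\alpha u)=0 .$$
The components of $R(s)\xi$ lie in $\mathcal K_1$. Hence each function $v^w:u\mapsto v(uw)$ belongs to $\mathcal E$.

Let $\mathcal E_0\subset\mathcal E$ consist of the functions vanishing on words of length at most $1$. It has finite codimension. For $f\in\mathcal E_0$, the vector $\sum_u\ell_{uw}f(u)$ lies in $\ker Q(s)$. By minimality, $v^w\perp\mathcal E_0$.

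So the $v^w$ span a finite-dimensional space, that is, the array $(v(uw))_{u,w}$ has finite rank. Modulo $\mathcal K_0$ we have $\ell_u^*v=\sum_w\ell_wv(uw)$. Hence the components of $\xi$ and $v$ lie in a finite-dimensional space invariant under all $\ell_\alpha^*$.

Choose a basis $\Xi=(\xi,\xi')$ of this space, written as a column. Then
$$\ell_\alpha^*\Xi=\hat T_\alpha\Xi,\qquad\hat T_\alpha=\begin{pmatrix}T_\alpha&0\\ *&T'_\alpha\end{pmatrix},\qquad L_{\hat T}=\begin{pmatrix}L_T&0\\J&L_{T'}\end{pmatrix}$$
for some pencil $J$. The tuple $T'$ is stable, because modulo $\mathcal K_0$,
$$\sum_{|u|=k}\|\ell_u^*\xi'\|^2=\sum_{|w|\ge k}\|\xi'(w)\|^2\to0 .$$
Since $\Xi=\sum\hat T_\alpha\ell_\alpha\Xi$, we have $L_{\hat T}(s)\Xi=0$. So $\xi'=-L_{T'}(s)^{-1}J(s)\xi$.

Write $(v,\xi)=\mathsf a\Xi$ with $\mathsf a$ constant. Let $\hat Q=(Q,R)$ and $\mathsf b=\hat Q_0\mathsf a+\sum\hat Q_\alpha\mathsf a\hat T_\alpha$. The equation for $v$ reads
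$$\mathsf b\Xi+\sum\hat Q_\alpha\mathsf a\,\ell_\alpha\Xi=0 .$$
Applying $\ell_\alpha^*$ gives $\hat Q_\alpha\mathsf a=-\mathsf b\hat T_\alpha$. Hence $\hat Q\mathsf a=\mathsf bL_{\hat T}$ as pencils. Multiply on the right by the column $(1,-L_{T'}^{-1}J)$ and use $L_T=ML$. ∎

## 4. Resolvent estimates under four moments

For a self-adjoint pencil let $G=(L(X)-z)^{-1}$, with $m\times m$ blocks $G_{ij}$. Put $g=N^{-1}\sum_iG_{ii}$. Let $G^{(i)}$ be the resolvent with index $i$ removed. Let $\Lambda(z)$ be the largest norm of a block of $G$ or of any $G^{(i)}$.

**Lemma 4.1.** *Fix $K,\varepsilon>0$. W.o.p., for all $|z|\le1$ with $\operatorname{Im}z\ge N^{-0.7}$,*
$$\Lambda(z)\le K\quad\Longrightarrow\quad\Lambda(z)\le\|g\|+\varepsilon\ \text{ and }\ \|D(g,z)\|\le\varepsilon .$$

*Proof.* By a net argument it suffices to treat one $z$. Condition on $G^{(i)}$ and suppose its blocks are bounded. Let $\mathsf G$ be the scalar matrix formed by one fixed entry of each block. By the Ward identity $GG^*=G^*G=\operatorname{Im}G/\operatorname{Im}z$, its rows and columns have squared length $O(N^{0.7})$.

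Let $x,y$ be the off-diagonal $i$th rows of two of the $X_\alpha$, possibly the same one. Write $x=x'+x''$, where $x'_k$ is the centered version of $x_k1_{|x_k|\le N^{-1/5}}$, and likewise for $y$. Since $\mathbb P(|x_k|>N^{-1/5})=O(N^{-6/5})$, at least $p$ entries exceed the threshold with probability $O(N^{-p/5})$. All entries are at most $\delta_N$. So for each fixed $\varepsilon'>0$, w.o.p. $\|x''\|_1+\|y''\|_1\le\varepsilon'$.

By Bernstein's inequality, w.o.p. all partial sums of $x'$ or $y'$ against a row or column of $\mathsf G$ are at most $N^{-0.1}$. Freedman's inequality, applied to the two triangular parts, then gives $|\sum_{j\ne k}x'_j\mathsf G_{jk}\bar y'_k|\le N^{-0.05}$. The diagonal part concentrates by Bernstein's inequality.

Thus, up to arbitrarily small errors w.o.p., the vectors $x^{\mathsf T}\mathsf G$ and $\mathsf G\bar y$ vanish entrywise, and $x^{\mathsf T}\mathsf G\bar y$ equals its conditional mean. On $\{\Lambda\le K\}$ the Schur complement formulas now give
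$$G_{ij}=o(1)\ \ (i\ne j),\qquad G^{(i)}_{jk}=G_{jk}+o(1),\qquad(A_0-z-S(g))G_{ii}=1+o(1).$$
Averaging gives $D=o(1)$, and then $G_{ii}=g+o(1)$. ∎

Next consider finitely many resolvents $G_b$, of possibly different pencils, including $G$. Assume that
$$|\operatorname{Im}z_b|\ge\frac c{Nh},\qquad N^{-1/2}\le h\le1,$$
and that all their blocks are bounded by a constant w.o.p. Put $\rho=h+\sum_b|\operatorname{Im}\operatorname{tr}g_b|$. Then
$$\|G_b\|\le CNh,\qquad\|G_b\|_{\rm HS}^2\le CN^2h\rho .\tag{7}$$
Let $\partial^\alpha_{ij}$ be the complexified derivative in $X_\alpha$ in the direction $E_{ji}+\epsilon_\alpha E_{ij}$.

**Lemma 4.2.** *Let $f$ be a smooth matrix-valued function of $(g_b)$ whose derivatives of order $0,\dots,3$ are polynomially bounded in $N$ and $(g_b)$. Then*
$$\mathbb E[D(g,z)f]=\mathbb E[\mathrm I+\mathrm{II}]+O(\mathbb E\mathcal R+N^{-10}),$$
*where*
$$\mathrm I=-\frac1{N^2}\sum_{\alpha,i,j}\epsilon_\alpha A_\alpha G_{ji}A_\alpha G_{ji}f,\qquad\mathrm{II}=\frac1{N^2}\sum_{\alpha,i,j}A_\alpha G_{ji}\,\partial_{ij}^\alpha f,$$
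$$\mathcal R=\frac\rho{\sqrt N}\sum_{k=0}^2h^k|\nabla^kf|+\frac\rho N\sum_{k=1}^3h^k\sup|\nabla^kf| .$$
*The supremum is over a ball of radius $Ch$ about $(g_b)$. Moreover $|\mathrm I|\le Ch\rho|f|$ and $|\mathrm{II}|\le Ch^2\rho|\nabla f|$.*

*Proof.* We have $D=S(g)g+N^{-1}\sum A_\alpha X^\alpha_{ij}G_{ji}$. For $i\ne j$, the entry $X_{ij}^\alpha$ is a real variable $y$ times a constant phase. Taylor's formula for $\Phi(y)=G_{ji}f$ gives
$$\mathbb E[y\Phi]=N^{-1}\mathbb E\Phi'+O\Big(N^{-3/2}\mathbb E|\Phi''|+N^{-2}\,\mathbb E\sup_{|y|\le\delta_N}|\Phi'''|\Big).$$
Since $\partial^\alpha_{ij}G_{ji}=-G_{jj}A_\alpha G_{ii}-\epsilon_\alpha G_{ji}A_\alpha G_{ji}$, the main terms cancel $S(g)g$ and leave $\mathrm I+\mathrm{II}$.

For the errors we may work on the event where the blocks are bounded. Put
$$\rho_{ij}=\sum_b\big(|\operatorname{Im}\operatorname{tr}(G_b)_{ii}|+|\operatorname{Im}\operatorname{tr}(G_b)_{jj}|\big).$$
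These numbers are bounded, and their average is at most $2\rho$. Rows and columns $i,j$ of $G_b$ have squared length $O(Nh\rho_{ij})$. Because $\delta_N\to0$, the resolvent identity shows that this bound and the bound on the blocks persist for all $|y|\le\delta_N$. So the first three $y$-derivatives of $g_b$ are $O(h\rho_{ij})$ throughout this interval.

Each term of $\partial_y^2G_{ji}$ contains $G_{ij}$ or $G_{ji}$. By (7), these have average size $O(\sqrt{h\rho})=O(\rho)$. Summing over $i,j$ gives $\mathcal R$, using $N^{-1}\le N^{-1/2}\rho$. The terms $i=j$, in the original sum and in the main terms, are $O(\mathcal R)$ in expectation by first-order Taylor expansion.

The bound on I follows from (7). The entries of $\partial_{ij}^\alpha g_b$ are $N^{-1}$ times combinations of entries of $G_baG_b$ with $a$ constant. So (7) and Cauchy–Schwarz also bound II. ∎

**Lemma 4.3.** *Let $Q$ be irreducible with $Q(s)$ not invertible. For each $k$, w.h.p. $Q(X)$ has at least $k$ singular values below $N^{-0.35}$.*

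*Proof.* Use the notation of Lemma 2.2, and let $C_0\ge1$ bound $M(i\eta)$. Resampling one row and column of the $X_\alpha$ changes $g(i\eta)$ by $O(1/(N\eta))$. By bounded differences, w.o.p. $\|g-\mathbb Eg\|\le N^{-0.05}$ for all $\eta\in[N^{-0.4},1]$.

Let $\eta_N\ge N^{-0.4}$ be minimal such that $\|\mathbb Eg(i\eta)\|\le C_0+1$ on $[\eta_N,1]$. Lemma 4.1 and continuity from $\eta=1$ show that w.o.p. $\Lambda\le C_0+3$ on this interval.

There Lemma 4.2, with $h=N^{-1/2}$ and $f=D^*$, gives $\mathbb E\|D\|^2\le CN^{-1/2}\mathbb E\|D\|+C/N$. Hence $\mathbb E\|D\|^2\le C/N$. Following [HST], observe that $g$ solves the Dyson equation exactly at $Z=i\eta-Dg^{-1}$, and $\|Z-i\eta\|=o_{\mathbb P}(\eta)$. By uniqueness and the resolvent identity,
$$\|g-M(i\eta)\|=\|M(Z)-M(i\eta)\|\le C\|Z-i\eta\|\psi(\eta)=o_{\mathbb P}(\eta\psi(\eta)).\tag{8}$$
As $\eta\psi$ is bounded, $\|\mathbb Eg(i\eta_N)\|\le C_0+o(1)$. This forces $\eta_N=N^{-0.4}$.

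Put $\psi_N(\eta)=\operatorname{Im}\operatorname{tr}g(i\eta)/\eta$. If fewer than $k$ singular values lie below $N^{-0.35}$, then
$$\psi_N(N^{-0.4})\le2\psi_N(N^{-0.35})+2kN^{-0.2}.$$
By (8) and $\psi\sim c\eta^{-\nu}$, this has probability tending to zero. ∎

## 5. The Airy limit for critical pencils

For a pencil with an edge, let $\kappa_k(L)$ be the $(Nn_-(L(s))+k)$th smallest eigenvalue of $L(X)$. By Lemma 2.1(b) applied inside the gap, w.h.p. these are exactly the eigenvalues above the gap.

Put $\bar L=\bar A_0+\sum\epsilon_\alpha\bar A_\alpha x_\alpha$, so that $\bar L(X)=L(X)^{\mathsf T}$. If $L$ is normalized, so is $\bar L$. Set $\vartheta=0$ if $L$ and $\bar L$ are unitarily inequivalent. Otherwise $\bar L=O^*LO$ with $O$ unitary. Then $O\bar O$ commutes with $L$, so it is a scalar $\vartheta=\pm1$.

If $\vartheta=-1$, all eigenvalues of $L(X)$ have even multiplicity. Indeed, the antiunitary map $u\mapsto O\bar u$ commutes with $L(X)$ and has square $-1$.

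**Theorem 5.1.** *Let $L$ be normalized. In finite-dimensional distributions, $(-N^{2/3}\kappa_k(L))_{k\ge1}$ converges to Airy$_2$ if $\vartheta=0$, and to Airy$_1$ if $\vartheta=1$. If $\vartheta=-1$ it converges to $2^{2/3}$Airy$_4$ with every point doubled.*

*For finitely many normalized pencils, none unitarily equivalent to another or to its conjugate, the convergence is joint and the limits are independent.*

*Proof.* Put $h=N^{-1/3}$, $z=h^2w$, and
$$\mathfrak s(w)=\frac th=\sum_{\lambda\in\operatorname{spec}L(X)}\frac1{N^{2/3}\lambda-w}-\frac{\operatorname{tr}M}h .$$

**Step 1: a weak law.** For each small $r>0$ there is $\delta>0$ such that w.o.p.
$$\|g-M\|\le r,\quad\Lambda\le\|M\|+1\qquad\text{for }|z|\le\delta,\ \operatorname{Im}z\ge N^{-0.7}.\tag{9}$$
By Proposition 2.3 we can choose $\delta$ so that $\|M(i\delta)-M\|<r/2$, and so that $\|D\|$ is bounded below when $\|g-M\|=r$ and $|z|\le\delta$. At $z=i\delta$ we have $\Lambda\le1/\delta$. There Lemma 4.1, compactness and uniqueness show that $g$ is within $r/2$ of $M(i\delta)$. Lemma 4.1 and continuity propagate (9) through the connected domain.

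Fix $r$ small. Let $\varphi(g)$ be a smooth cutoff supported where (3) holds and equal to $1$ for $\|g-M\|\le2r$. Expressions involving $\chi$ are understood on the event (9), whose complement contributes negligibly.

**Step 2: moments and tightness.** We use a recursive moment estimate in the style of [LS, BMP]. Let $\operatorname{Im}w\asymp1$, $\operatorname{Re}w\le C$ and $|z|\le\delta$. Put
$$\zeta=\chi(t)/h,\qquad b=\sqrt{-w},\qquad Y=(\zeta^2-b^2)/b,\qquad\Delta=\min_\pm|\zeta\pm b| .$$
Then $|b|\ge c$, $|\operatorname{Im}b|\le C$, and $|bY|\ge\Delta\max(\Delta,|b|)$. Also $\operatorname{Im}\zeta$ and $\operatorname{Im}\mathfrak s$ agree within a factor $2$. Hence
$$\Delta\le|Y|,\qquad\rho\le Ch|b|^{1/2}(1+|Y|)^{1/2},\qquad h^k|\nabla^kY|\le C(1+|Y|)^{1/2}\quad(1\le k\le3).$$

Apply Lemma 4.2 with $f=\varphi\,\mathsf K(g,z)\,\bar Y|Y|^{2q-2}$ for an integer $q\ge8$, and take the trace. By (3), the left side is $h^2b\,\mathbb E|Y|^{2q}$. The right side is bounded by $C\mathbb E[h\rho(|Y|^{2q-1}+|Y|^{2q-3}+h^2)]$. Therefore
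$$\mathbb E|Y|^{2q}\le C|b|^{-1/2}\,\mathbb E\big(|Y|^{2q-1/2}+|Y|^{2q-3}+h^2\big).$$
By Young's inequality and $h^2|b|^2\le1$,
$$\mathbb E|Y|^{2q}\le C\big(|b|^{-q/3}+h^2|b|^{-1/2}\big)\le C|w|^{-5/4}.\tag{10}$$
In particular, all moments of $\mathfrak s(w)$ are bounded uniformly in $N$, locally uniformly in nonreal $w$.

Take $w=-x+i$ with $x\ge16$. An eigenvalue with $|N^{2/3}\lambda+x|\le1$ forces $\operatorname{Im}\zeta\ge1/4$, whereas $|\operatorname{Im}b|\le1/8$. So it forces $|Y|\ge1/8$. Sum (10) over integers $K\le x\le\delta/(2h^2)$, and use (S) for the rest of the gap. This gives
$$\limsup_N\mathbb P\big(N^{2/3}\kappa_1(L)<-K\big)\le CK^{-1/4}.\tag{11}$$

**Step 3: contracting two resolvents.** From now on all $w$ range over compact sets of nonreal numbers. Let $G'$ be a resolvent of a normalized pencil $L'$. Let $\Pi,\Pi'$ be the spectral projections of $L(X),L'(X)$ on $[-\delta',\delta']$, and let $e_{bc}$ denote matrix units.

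By Lemma 3.1 and (6), for small $\delta'$ we have w.h.p.
$$\|\Pi(e_{bc}-\delta_{bc}/m)\Pi\|\le\varepsilon .$$
Likewise $\|\Pi e_{bc}\Pi'\|\le\varepsilon$ if $L,L'$ are inequivalent. Also $\|(1-\Pi)G\|_{\rm HS}=O(\sqrt N)=o(N\sqrt{h\rho})$, and similarly for $G'$.

The entries of the tensor below are $\operatorname{Tr}(Ge_{bc}G'^ke_{da})$. So for $k=1,2$ and $L'=L$,
$$\sum_{i,j}G_{ji}\otimes(G'^k)_{ij}=\frac{\operatorname{Tr}GG'^k}{m^2}\sum_{a,b}e_{ab}\otimes e_{ba}+o_{\mathbb P}(1)\,N^2h\rho\,(Nh)^{k-1}.\tag{12}$$
For inequivalent $L,L'$ the main term is absent. By (7), the factor $o_{\mathbb P}(1)$ is also bounded.

**Step 4: loop equations.** Let $F=\Psi\prod_{k=2}^p\mathfrak s(w_k)$. Here $\Psi$ is a smooth function, with bounded derivatives and values in $[1,2]$, of finitely many values of the functions $\mathfrak s$ of the other pencils. Apply Lemma 4.2 at $z=h^2w_1$ with $f=\varphi\mathsf KF$, and take the trace.

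By (3) and the moment bounds, the left side is $h^2\mathbb E[(w_1+\mathfrak s(w_1)^2)F]+o(h^2)$. The error $\mathbb E\mathcal R$ is $O(N^{-5/6})=o(h^2)$. Derivatives of $\varphi\mathsf K$ contribute $O(h^3)$ to II. Since $g\to M$ in probability, we may replace $\varphi\mathsf K$ by $\mathsf K_0=M^{-1}/m$ in I and II. The errors in (12) contribute $o(h^2)$ by Cauchy–Schwarz. By (4),
$$m^{-2}\sum_\alpha\operatorname{tr}(\mathsf K_0A_\alpha^2)=1.\tag{13}$$

To evaluate II, use
$$\partial^\alpha_{ij}\operatorname{tr}g'=-N^{-1}\big[\operatorname{tr}A'_\alpha(G'^2)_{ij}+\epsilon_\alpha\operatorname{tr}A'_\alpha(G'^2)_{ji}\big].$$
The second summand is the first one formed with $\bar L'$. So derivatives of $\Psi$ are negligible by (12). For $L'=L$, the second summand is negligible if $\vartheta=0$ and equals the first otherwise. With $G_k=G(h^2w_k)$, (12) and (13) show that the contribution of the factor $\mathfrak s(w_k)$ is obtained by replacing it with
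$$-(1+|\vartheta|)\frac{\operatorname{Tr}GG_k^2}{hN^3}=-(1+|\vartheta|)\,h^2\,\partial_{w_k}\frac{\mathfrak s(w_1)-\mathfrak s(w_k)}{w_1-w_k}.$$

To evaluate I, note that $G_{ji}$ is the transpose of the $(i,j)$ block of the resolvent of $\bar L(X)$. So I is negligible if $\vartheta=0$. Otherwise $G_{ji}=O^{\mathsf T}(G_{ij})^{\mathsf T}\bar O$. Using $\sum e_{ab}Ze_{ab}=Z^{\mathsf T}$ and $\epsilon_\alpha OA_\alpha^{\mathsf T}=A_\alpha O$, we get
$$\epsilon_\alpha\sum_{a,b}\operatorname{tr}\big(\mathsf K_0A_\alpha e_{ab}A_\alpha O^{\mathsf T}e_{ab}\bar O\big)=\vartheta\operatorname{tr}(\mathsf K_0A_\alpha^2).$$
Thus I contributes $-\vartheta N^{-2}(\operatorname{Tr}G^2)F=-\vartheta h^2\mathfrak s'(w_1)F$.

We have proved (1) under the probability measure $\Psi\,d\mathbb P/\mathbb E\Psi$, with coefficients $\vartheta$ and $1+|\vartheta|$ in place of $\frac2\beta-1$ and $\frac2\beta$. For $\vartheta=0$ this is $\beta=2$, and for $\vartheta=1$ it is $\beta=1$. For $\vartheta=-1$, the function $2^{-1/3}\mathfrak s(2^{2/3}w)$ counts each double eigenvalue once and satisfies (1) with $\beta=4$.

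By (BH), the point process has the stated limit under each of these measures. The functions $\mathfrak s$ are jointly tight for locally uniform convergence, and they determine their point processes continuously. Since $\Psi$ is arbitrary, in any joint subsequential limit each process is independent of all the others taken together. Finally, (11) turns vague convergence into convergence of the ordered points. ∎

## 6. Arbitrary pencils

**Theorem 6.1.** *Let $L$ have an edge and normal form (5), with $H=\bigoplus(L_j\otimes1_{k_j})\oplus H_0$. There are constants $c_{jl}\ge0$, $l\le k_j$, with the following properties. Let $\nu_k$ be the $k$th smallest of the numbers $c_{jl}\kappa_a(L_j)$, or $+\infty$ if there are no $L_j$.*

*(a) If $Q(s)$ is invertible (including the case $U=0$), then all $c_{jl}>0$, and*
$$\kappa_k(L)=\nu_k+o_{\mathbb P}(N^{-2/3}),\qquad\mu_L[0,x]\sim\frac2{3\pi}\sum_{j,l}(x/c_{jl})^{3/2}.$$

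*(b) Otherwise $\kappa_k(L)=\min(\nu_k,0)+o_{\mathbb P}(N^{-2/3})$, and $\int|x|^{-1}d\mu_L=\infty$.*

*Proof.* Put $\mathcal N_L(\lambda)=n_-(L(X)-\lambda)-Nn_-(L(s))$. By Theorem 5.1, $\kappa_a(L_j)=O_{\mathbb P}(N^{-2/3})$ for each fixed $a$.

(a) Let $E(y,v,v')=(v-Q^{-1}Ry,\iota y,v')$. This is a regular invertible expression, and
$$\hat H=E^*LE=H\oplus\begin{pmatrix}0&Q^*\\Q&R'\end{pmatrix}$$
is split, with the same $L_j$. Let $\gamma_{jl}>0$ be the eigenvalues of $\omega_j(E^*E)$, and put $c_{jl}=1/\gamma_{jl}$. By (6), $E^*(L-\lambda)E$ lies between
$$\hat H-\lambda\,\omega(E^*E)\pm|\lambda|(\varepsilon+K\hat H^2).$$
All terms here commute. So w.h.p., for all $|\lambda|\le\lambda_0(\varepsilon)$,
$$\sum_{j,l}\mathcal N_{L_j}(\gamma_{jl}\lambda-2\varepsilon|\lambda|)\le\mathcal N_L(\lambda)\le\sum_{j,l}\mathcal N_{L_j}(\gamma_{jl}\lambda+2\varepsilon|\lambda|).$$
We used Lemma 2.1(b) for the invertible summand. This proves the assertion about $\kappa_k$. The same inequalities at $s$, with Proposition 2.3(d), give the asymptotics of $\mu_L$.

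(b) Choose $K_0$ so that $\tilde L=L+K_0L^2$ satisfies $\tilde L(s)\ge|L(s)|$. W.h.p. the eigenvalues of $L(X)$ below the gap give eigenvalues of $\tilde L(X)$ above a positive constant. By min–max, a $k$-dimensional space on which $\tilde L(X)\le\theta=o(1)$ therefore forces $\kappa_k(L)\le\theta$.

*Points at zero.* At $(v,0,0)$ the form of $\tilde L$ is $K_0\|Qv\|^2$. If $\dim U>\dim W$, then $Q(X)$ has a kernel of dimension at least $N$, and $\mu_L$ has an atom at $0$.

Otherwise $Q$ is block triangular, with an irreducible diagonal block $Q'$ that is not invertible at $s$. The $k$th smallest singular value of $Q(X)$ is at most that of $Q'(X)$. Indeed, $Q'^{-1}$ is a block of $Q^{-1}$, and the singular case follows by continuity. By Lemma 4.3, in either case w.h.p.
$$\kappa_k(L)\le K_0N^{-0.7}.\tag{14}$$

At $s$, min–max gives $\mu_L[-K_0x,K_0x]\ge\mu_{Q^*Q}[0,x]$. In the square case Lemma 2.2 gives $\|Q(s)^{-1}\|_{L^2}\ge\|Q'(s)^{-1}\|_{L^2}=\infty$. So $\int|x|^{-1}d\mu_L=\infty$.

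*Lower bound.* For $K\ge1$ define the regular expression
$$J_K=\iota^*\iota+R^*(K^{-1}+QQ^*)^{-1}R .$$
Its quadratic form is
$$\langle y,J_Ky\rangle=\min_v\big(\|v\|^2+\|\iota y\|^2+K\|Qv+Ry\|^2\big).\tag{15}$$
The matrices $\omega_j(J_K)$ are positive definite and increase with $K$. Their ordered eigenvalues $\gamma_{jl}(K)$ increase to limits $\gamma_{jl}\in(0,\infty]$. Put $c_{jl}=1/\gamma_{jl}$.

Restrict $L(X)+\delta$ to the subspace $v'=\delta K(Qv+Ry)$, which has codimension $N\dim W$. For small $\delta>0$, (5) and (15) show that the form there is at least $\langle y,(H+\delta J_K)y\rangle$. Hence
$$n_-(L(X)+\delta)\le N\dim W+n_-\big(H(X)+\delta J_K(X)\big).$$
Apply (6) as in part (a), and use $n_-(L(s))=\dim W+n_-(H(s))$. W.h.p., for all $0<\delta\le\delta_0(K,\varepsilon)$,
$$\mathcal N_L(-\delta)\le\sum_{j,l}\mathcal N_{L_j}\big(-\delta(\gamma_{jl}(K)-2\varepsilon)\big).$$
Let $N\to\infty$, then $\varepsilon\to0$ and $K\to\infty$. This gives $\kappa_k(L)\ge\min(\nu_k,0)-o_{\mathbb P}(N^{-2/3})$.

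*Upper bound.* Let $Z_j\subset\mathbb C^{k_j}$ be the subspace on which the forms $\omega_j(J_K)$ stay bounded. By min–max and compactness, the finite $\gamma_{jl}$ are the eigenvalues of the limiting form on $Z_j$. Let $e_{jl}$ be an orthonormal eigenbasis. If all $Z_j=0$, then (14) finishes the proof.

Take a unit null vector $\xi$ of $L_j$ in the representation it generates. By (15) and weak compactness, for $e\in Z_j$ the equation
$$Q(s)v+R(s)(\xi\otimes e)=0$$
is solvable. Its least-norm solution $v_e$ is linear in $e$, and the limiting form at $e$ equals $\|v_e\|^2+\|\iota(\xi\otimes e)\|^2$.

Lemma 3.3 gives a regular expression $\mathsf r_{jl}$ for each $e_{jl}$. Put $H'=\bigoplus_jL_j\otimes1_{\dim Z_j}$. For $u=(u_{jl})$ put
$$Eu=\Big(\sum\mathsf r_{jl}u_{jl},\ \iota\sum u_{jl}\otimes e_{jl},\ 0\Big).$$
By construction $\omega_j(E^*E)=\operatorname{diag}(\gamma_{jl})$. By (5) and Lemma 3.3, at $X$ we have
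$$E^*LE=H',\qquad\|LEu\|\le C\|H'u\|.$$

Let $\nu'_k$ be the $k$th smallest of the numbers $\kappa_a(L_j)/\gamma_{jl}$ with $\gamma_{jl}<\infty$. Let $u$ range over the span of the eigenvectors of $H'(X)$ corresponding to the first $k$ of them. By (6),
$$\|Eu\|^2=(1+o_{\mathbb P}(1))\langle u,\omega(E^*E)u\rangle .$$
Also
$$\langle Eu,\tilde LEu\rangle\le\nu'_k\langle u,\omega(E^*E)u\rangle+O_{\mathbb P}(N^{-4/3})\|u\|^2 .$$
So $\kappa_k(L)\le\nu_k'+o_{\mathbb P}(N^{-2/3})$. Combine this with (14) and $\min(\nu_k',0)=\min(\nu_k,0)$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.1.** Put $F=\lambda_+-P$. Anderson's self-adjoint linearization [A] gives pencils $b$ and $\mathsf d=\mathsf d^*$, with $\mathsf d$ invertible over $\mathbb C\langle x\rangle$, such that $F=-b\mathsf d^{-1}b^*$. For small $\theta>0$ put
$$L_\theta=\begin{pmatrix}0&b/\theta\\b^*/\theta&\mathsf d/\theta^2\end{pmatrix}.$$
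For $|\lambda|\le1$, at $s$ and w.h.p. at $X$, the operator $L_\theta-\lambda$ is congruent to
$$\big(F-\lambda+O(\theta^2|\lambda|)\big)\oplus(\mathsf d-\theta^2\lambda).$$
So $L_\theta$ has an edge, and
$$\kappa_k(L_\theta)=(1+O(\theta^2))(\lambda_+-\lambda_k).\tag{16}$$
Moreover $\mu_{L_\theta}[0,x]$ lies between $\mu_F[0,(1\pm C\theta^2)x]$. Hence $L_\theta$ is in case (a) of Theorem 6.1 exactly when the edge of $P$ is soft.

Theorems 5.1 and 6.1 give a limit of the required form for $(-N^{2/3}\kappa_k(L_\theta))_k$. Conjugate blocks have equal spectra and share one Airy process. A block with $\vartheta=-1$ contributes the constant $2^{2/3}c_{jl}$ twice, which leaves $\sum c_{jl}^{-3/2}$ unchanged. In case (b) we add a process with constant $0$.

The number of constants is bounded independently of $\theta$. The constants are bounded too, because by (16) the limit laws are tight in $\theta$, and $\mathbb P(\mathrm{TW}_\beta>1)>0$. In the soft case, the comparison of measures shows that $\sum c_{jl}(\theta)^{-3/2}$ has a finite limit as $\theta\to0$. This limit gives the asymptotics of $\mu_F$ and keeps the constants away from $0$.

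Choose $\theta\to0$ along a sequence on which the indices and multiplicities are fixed and the constants converge. Then (16) proves the theorem. ∎

**Proof of Corollary 1.2.** Apply Theorem 1.1 to $\begin{pmatrix}0&P\\P^*&0\end{pmatrix}$. It remains to show that a self-adjoint $P$, homogeneous of degree $q\ge1$ and with $\lambda_+\ne0$, has a soft edge.

Otherwise $Q(s)$ has dense range but is not invertible. So there are unit vectors $v_i$, in $U$ tensored with Fock space, such that $L_\theta(s)v_i\to0$. By (5), $\langle v_i,L_\theta(ts)v_i\rangle=0$ for all real $t$.

Write $L_\theta=E^*(F\oplus\mathsf d)E$ with $E$ invertible over $\mathbb C\langle x\rangle$. Then $E(s)v_i=(u_i,o(1))$, with $\|u_i\|\ge c$ and $F(s)u_i\to0$. Differentiating at $t=1$ gives
$$0=-q\langle u_i,P(s)u_i\rangle+o(1)=-q\lambda_+\|u_i\|^2+o(1),$$
a contradiction. ∎

**Proof of Corollary 1.3.** A square matrix over $\mathbb C\langle x\rangle$ is an *atom* if it is not invertible, does not factor through a smaller size, and is not a product of two noninvertible square matrices. This property is preserved by adding an identity block and by multiplying by invertible matrices [C, Chapter 3]. So $L_\theta$ is an atom.

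Splitting variables into real and imaginary parts does not change the span of the coefficients. We may therefore compute the normal form in the original variables. The block $Q$ is square, since otherwise $L_\theta$ would factor through a smaller size. After reordering columns, (5) is block triangular, with diagonal blocks $Q^*$, the irreducible summands of $H$, and $Q$.

Exactly one of these blocks is noninvertible over $\mathbb C\langle x\rangle$. It is neither $Q$ nor $Q^*$, since those two are invertible together. So we are in case (a) of Theorem 6.1, with one critical block $L_1$ of multiplicity one.

In the complex case, the two halves of each original variable have coefficients $c'A_\alpha$ and $c''A_\alpha$ in $L_1$, with $c',c''>0$. An equivalence $\bar L_1=O^*L_1O$ would give $\bar A_\alpha=O^*A_\alpha O=-\bar A_\alpha$ for all $\alpha\ge1$. This is impossible for a critical pencil. So $\beta=2$.

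In the real case, carry out the linearization and the decomposition over $\mathbb R$. The same argument gives one noninvertible block $L_1$, now real and irreducible over $\mathbb R$. Suppose it had a proper nonzero complex subspace $V$ of defect $0$. By supermodularity, the real subspaces $V\cap\bar V$ and $V+\bar V$ also have defect $0$, so $V\oplus\bar V$ is the whole space. Then $L_1$ is equivalent to a direct sum of two conjugate pencils, both noninvertible, contradicting the atom property.

So $L_1$ is irreducible over $\mathbb C$. Its matrices $M$ and $B$ are real, hence so is its normalization. Thus $O=1$ and $\beta=1$. ∎
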